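# Ergodicity of cylindrical transformations with logarithmic and power singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fayad and Lemańczyk proved that a zero-mean cocycle with one logarithmic singularity is ergodic over almost every rotation. We prove this for every irrational rotation, and also for all integrable power singularities. We extend the result to every ergodic interval exchange under an explicit condition on the coefficients of the singularities, and to almost every interval exchange for all coefficients that are not all zero. As a consequence we prove a conjecture of Berk, Frączek and Trujillo on extensions of typical locally Hamiltonian flows, without its vanishing hypotheses.

## 1. Introduction

For a map $T$ preserving Lebesgue measure on the circle or on $I=[0,1)$, and a real function $\varphi$, put
$$T_\varphi(x,y)=(Tx,\,y+\varphi(x)),\qquad S_n\varphi=\sum_{0\le j<n}\varphi\circ T^j .$$
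Ergodicity always refers to Lebesgue measure. We write $\varphi^{(k)}$ for the $k$-th derivative, and $u\asymp v$ if $u/v$ lies between two positive constants.

### Previous results

For rotations and zero-mean $\varphi$ with one logarithmic singularity, $T_\varphi$ is known to be ergodic for every irrational angle if the singularity is symmetric (Frączek–Lemańczyk [FrL]), and for almost every angle in general (Fayad–Lemańczyk [FaL]). The paper [FaL] leaves three problems open: arbitrary irrational angles, power singularities (for which no ergodic example was known), and interval exchange transformations (IETs). The first two are raised again by Dolgopyat and Fayad [DF].

To my knowledge, the best later results are the following.

* Frączek and Ulcigrai [FU] treat almost every IET and *symmetric* logarithmic singularities, after subtracting a suitable piecewise constant correction from $\varphi$.
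* Berk, Trujillo and Ulcigrai [BTU] treat almost every IET with symmetric permutation, and odd cocycles with symmetric logarithmic singularities.
* Berk, Frączek and Trujillo [BFT] treat almost every IET with symmetric permutation, and antisymmetric piecewise monotone cocycles. Their singularities have the form $\theta(1/s)$ with $\theta$ slowly varying and $\int^\infty dx/(x\theta(x))=\infty$. This allows asymmetric logarithms but excludes all powers. They also formulate a conjecture for flows and prove two cases of it (see Section 6).

### New results

**Theorem 1.** *Let $T$ be any irrational rotation, and let $\varphi\in C^2(\mathbb T\setminus\{x_0\})$ have zero mean. Suppose that for some $\gamma_+,\gamma_-\in[0,1)$,*
$$|\varphi''(x_0\pm s)|\asymp s^{-2-\gamma_\pm}\qquad(s\downarrow0).$$
*Then $T_\varphi$ is ergodic. The same holds if, on one of the two sides of $x_0$, $\varphi''$ is instead bounded.*

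The case $\gamma_\pm=0$ gives the main theorem of [FaL] with "almost every" replaced by "every irrational". Positive exponents give the integrable power singularities.

Now let $0=a_0<\dots<a_d=1$, with $d\ge2$, and put $D=\{a_1,\dots,a_{d-1}\}$. An IET is a bijection of $I$ that is a translation on each $[a_{i-1},a_i)$. Points of $D$ are allowed to be continuity points.

For $\gamma\in[0,1)$, let $\mathcal C_\gamma$ be the set of $\varphi\in C^2([0,1]\setminus D)$ for which the finite limits
$$c^\pm(a)=\lim_{s\downarrow0}s^{2+\gamma}\varphi''(a\pm s),\qquad a\in D,$$
exist. Thus $\mathcal C_0$ describes logarithmic singularities as in [FaL]. Let $\mathcal C^\infty_\gamma$ consist of the smooth $\varphi\in\mathcal C_\gamma$ with $|\varphi^{(k)}|\le C_k\operatorname{dist}(\cdot,D)^{-k-\gamma}$ for all $k\ge2$.

Call $c\in\mathbb R^D$ *nonresonant* if
$$\sum_{a\in S}m_a\,c(a)\ne0\quad\text{whenever }\emptyset\ne S\subset D,\ \ m\in\mathbb Z_{\ge1},\ \ m_a\in\{m,m+1\}.$$
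Nonresonant vectors form a set of full measure, which contains all vectors of constant strict sign.

**Theorem 2.** *Let $T$ be any ergodic IET and let $\varphi\in C^2([0,1]\setminus D)$ have zero mean. Then $T_\varphi$ is ergodic in each of the following cases.*

*(a) There is $\epsilon\in\{1,-1\}$ such that for each $a\in D$, as $s\downarrow0$, we have $\varphi''(a-s)\asymp s^{-2-\gamma}$, and either $\epsilon\varphi''(a+s)\asymp s^{-2-\gamma'}$ or $\varphi''(a+s)$ is bounded. The exponents $\gamma,\gamma'\in[0,1)$ may depend on $a$.*

*(b) $\varphi\in\mathcal C_\gamma^\infty$ for some $\gamma\in[0,1)$, and both $c^+$ and $c^-$ are nonresonant.*

**Theorem 3.** *For every irreducible permutation and almost every length vector, the IET $T$ has the following property. Let $\varphi=\varphi_0+g$ have zero mean, where*

* *$\varphi_0$ belongs to $\mathcal C_0$ or to some $\mathcal C^\infty_\gamma$, and at least one coefficient $c^\pm(a)$ is nonzero;*
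* *$g$ is absolutely continuous on each $(a_{i-1},a_i)$.*

*Then $T_\varphi$ is ergodic.*

No symmetry and no correction is required. This answers the IET problem of [FaL] for almost every IET, and Theorem 2 answers it for every ergodic IET under conditions on the coefficients. Section 7 shows that the restriction on the coefficients in Theorem 2 and the restriction on $T$ in Theorem 3 cannot both be dropped. The application to flows is Corollary 9.

**Remark.** Singularities at $0$ and $1$ can be moved to $D$. Let $u$ be $\varphi$ times a smooth cutoff that equals $1$ near $\{0,1\}$ and has small support. Then $\varphi+u\circ T-u$ defines an isomorphic skew product and is regular at $0$ and $1$. The two removed singularities are added to those at the one-sided preimages of $0$ and $1$.

### Method

The works above construct special times at which the Birkhoff sums are controlled. We instead use arbitrary recurrence times, and rescale $S_n\varphi$ around the recurrent point until its oscillation has order one. Recurrence times and the Lebesgue density theorem were combined by Chevallier and Conze [CC] for discontinuous cocycles over badly approximable toral rotations. For Theorem 3 we add a counting argument, which shows that recurrence cannot be confined to a sparse set of time scales.

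## 2. An ergodicity criterion

Write $x_j=T^jx$. A *return to $B$* is a pair $(x,n)$ with $n\ge1$ and
$$x\in B,\qquad x_n\in B,\qquad |S_n\varphi(x)|\le1 .$$
We work with sequences of returns and suppress the index of the sequence. Constants do not depend on this index.

**Proposition 4.** *Let $T$ be an ergodic IET and let $\varphi$ be measurable. Suppose that for every set $B$ of positive measure there are an integer $k\ge1$, constants $c,C>0$, and a sequence of returns $(x,n)$ to $B$, with associated numbers $r\to0^+$ and $\Lambda\ge c$ and functions $f\in C^k[0,1]$, such that:*

1. *$T^n$ is a translation on $[x,x+r]$;*
2. *$\sup_{t\in[0,1]}|S_n\varphi(x+rt)-f(t)|\to0$;*
3. *$\Lambda\le|f^{(k)}|\le C\Lambda$ on $[0,1]$.*

*Then $T_\varphi$ is ergodic.*

*Proof.* Suppose that $A$ is an invariant set which is neither null nor conull. Put $h(x,y)=\varepsilon^{-1}\int_y^{y+\varepsilon}1_A(x,z)\,dz$. This function is continuous in $y$. For $x$ in a conull $T$-invariant set $X_0$,
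$$h(T^nx,\,y+S_n\varphi(x))=h(x,y)\quad\text{for all }y\in\mathbb R,\ n\ge1.\tag{1}$$

For some rational $\varepsilon>0$, the function $h(x,\cdot)$ is nonconstant for a positive-measure set of $x$. Otherwise $1_A$ would depend only on $x$, contrary to the ergodicity of $T$. Fix this $\varepsilon$.

By Lusin's theorem there is a compact set $E\subset X_0$ of positive measure on which $x\mapsto h(x,\cdot)$ is continuous for locally uniform convergence, and on which each $h(x,\cdot)$ is nonconstant. By the density theorem and Egorov's theorem there is $B\subset E$ of positive measure such that
$$|E\cap[z,z+\rho]|/\rho\to1\quad(\rho\downarrow0),\quad\text{uniformly for }z\in B.\tag{2}$$

Apply the hypothesis to $B$. Define $\tau\in(0,1]$ by
$$\sum_{j=1}^{k-1}|f^{(j)}(0)|\tau^j+\Lambda\tau^k=c,\tag{3}$$
and put $F(t)=f(\tau t)$. The values $f(0)$ are bounded, so the functions $F$ are bounded in $C^k[0,1]$. Along a subsequence they converge in $C^{k-1}$ to a function $F_\infty$.

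This limit is not constant. If it were, then $F^{(j)}(0)\to0$ for $1\le j<k$, and
$$\Lambda\tau^k\le|F^{(k-1)}(1)-F^{(k-1)}(0)|\to0,$$
contradicting (3).

Pass to a subsequence with $x\to u\in E$ and $x_n\to v\in E$. Fix $t\in[0,1]$. By (2) we can choose $t'\to t$ in $[0,1]$ such that both $x+r\tau t'$ and its image $T^n(x+r\tau t')=x_n+r\tau t'$ belong to $E$. Apply (1) at $x+r\tau t'$ and pass to the limit:
$$h(v,\,y+F_\infty(t))=h(u,y)\quad\text{for all }y\in\mathbb R,\ t\in[0,1].$$
Thus every number $F_\infty(t)-F_\infty(0)$ is a period of $h(v,\cdot)$. These numbers fill a nondegenerate interval, so $h(v,\cdot)$ is constant. This contradicts $v\in E$. ∎

It suffices to verify conditions 1–3 for $t$ in a fixed interval $[0,t_0]$, since we may replace $r$ by $t_0r$.

Atkinson's theorem [A] says that $T_\varphi$ is conservative if $T$ is ergodic and $\varphi\in L^1$ has zero mean. Applying recurrence to $B\times[0,1]$ gives:

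$(*)$ *For almost every $x\in B$ there are infinitely many $n$ such that $(x,n)$ is a return to $B$.*

When using $(*)$ we fix such a point $x\neq0$ whose forward orbit is dense and avoids $D$.

## 3. Proof of Theorems 1 and 2(a)

Assume the hypotheses of Theorem 2(a). Put $k=2$ if $\epsilon=1$, and $k=1$ if $\epsilon=-1$. Call a side of a point of $D$ *singular* if $\varphi''$ is unbounded there. Every left side is singular.

At distance $s$ from a singular side with exponent $\gamma$ we have $\varphi^{(k)}\asymp s^{-k-\gamma}$, with positive sign. For $k=1$ this follows by integrating $\varphi''$. Away from the singular sides $\varphi^{(k)}$ is bounded. Choose $C_0$ with $w:=\varphi^{(k)}+C_0\ge1$, and note that $\int w=\infty$.

For $y\in[a_{i-1},a_i)$, let $\delta(y)$ be the distance to the nearest singular end of this interval, with $\delta(y)=1$ if there is none. Then $w\ge c\,\delta^{-k}$, and
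$$w(y+t)\asymp w(y)\quad\text{for }0\le t\le\delta(y)/2,\ \ y+t\le1.$$

Given $B$, take $x$ and $n\to\infty$ from $(*)$. By the ergodic theorem we may assume that $W:=S_nw(x)$ satisfies $W/n\to\infty$. Put $r=\frac12\min_{j<n}\delta(x_j)$. Then $r\to0$, and $r^kW$ is bounded below by a positive constant.

Since every left side is singular, the intervals $[x_j,x_j+r]$, $j<n$, miss $D$. So once $x+r<1$, each $T^j$ with $j\le n$ is a translation on $[x,x+r]$. For $f(t)=S_n\varphi(x+rt)$ we obtain
$$f^{(k)}(t)=r^k\Big(\sum_{j<n}w(x_j+rt)-C_0n\Big)\asymp r^kW\qquad(0\le t\le1).$$
Proposition 4 applies, which proves Theorem 2(a).

For Theorem 1, reflect the circle and change the sign of $\varphi$ if necessary, so that $\varphi''\to+\infty$ on the left of $x_0$. Cut the circle at $Tx_0$. The rotation becomes an exchange of two intervals with $D=\{x_0\}$, and Theorem 2(a) applies. ∎

## 4. Singularities of arbitrary signs

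When the signs are arbitrary, different singularities can cancel. We record them by a signed measure.

Let $\varphi\in\mathcal C_\gamma$. Consider a sequence of data $(x,n,r,M)$, with $r\to0^+$ and $M\ge1$, such that:

* $(x-r,x+r)\subset I$, and $\operatorname{dist}(x_j,D)\ge r$ for $0\le j<n$;
* every interval of length $r$ contains $x_j$ for at most $CM$ indices $j<n$.

Then $T^j$ is a translation on $(x-r,x+r)$ for $0\le j\le n$. Put
$$s_{a,j}=\frac{a-x_j}{r},\qquad \nu=\frac1M\sum_{a\in D}\sum_{j<n}c_{a,j}\,\delta_{s_{a,j}},$$
where $c_{a,j}=c^-(a)$ if $x_j<a$, and $c_{a,j}=c^+(a)$ otherwise.

The measures $\nu$ are supported in $\{|s|\ge1\}$ and have uniformly bounded variation on unit intervals. After passing to a subsequence, they converge vaguely to a measure $\nu_\infty$ with the same properties.

**Lemma 5.** *Put $f(t)=S_n\varphi(x+rt)$ and $\Lambda=Mr^{-\gamma}\ge1$, and suppose $\nu_\infty\ne0$. Then $f''/\Lambda$ converges uniformly on $[0,\frac12]$ to a function $G$ which is real analytic on $(-1,1)$ and not identically zero.*

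*If $\varphi\in\mathcal C_\gamma^\infty$, there are $k\ge2$ and $t_0>0$ such that eventually $|f^{(k)}|\asymp\Lambda$ on $[0,t_0]$.*

*Proof.* Let $p=2+\gamma$. For $t\in[0,\frac12]$ and $q\ge2$, the counting hypothesis gives
$$\sum_{a,j}|s_{a,j}-t|^{-q}\le C_qM.\tag{4}$$
It also gives $n=O(M/r)$.

For each $\varepsilon>0$ there is $C_\varepsilon$ such that, with $y=x_j+rt$,
$$\Big|\varphi''(y)-\sum_ac_{a,j}|a-y|^{-p}\Big|\le\varepsilon\sum_a|a-y|^{-p}+C_\varepsilon .$$
Sum over $j$ and multiply by $r^2/\Lambda$. By (4),
$$f''(t)/\Lambda=\int|s-t|^{-p}\,d\nu(s)+O(\varepsilon)+O(C_\varepsilon r).$$
The tails of these integrals are uniformly small. Hence $f''/\Lambda$ converges uniformly to $G(t)=\int|s-t|^{-p}\,d\nu_\infty(s)$.

The function $G$ is analytic on $(-1,1)$, and
$$G^{(l)}(0)=p(p+1)\cdots(p+l-1)\int s^{-l}|s|^{-p}\,d\nu_\infty(s)\qquad(l\ge0).$$
The image of $|s|^{-p}\nu_\infty$ under $s\mapsto1/s$ is a nonzero finite signed measure on $[-1,1]$. By the Weierstrass theorem it has a nonzero moment. So $G^{(l)}(0)\ne0$ for some $l$.

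If $\varphi\in\mathcal C^\infty_\gamma$, then (4) gives $|f^{(k)}|\le C_k'\Lambda$ for every $k\ge2$. By Arzelà–Ascoli, $f^{(l+2)}/\Lambda\to G^{(l)}$ uniformly. Take $k=l+2$ and $t_0$ small. ∎

### Proof of Theorem 2(b)

Given $B$, take $x$ and $n\to\infty$ from $(*)$. Put $r=\min_{j<n}\operatorname{dist}(x_j,D)$, so that $r\to0$.

*Step 1: the orbit segment is a union of well-separated arithmetic progressions.* Let
$$L=\{0<l<n:\ |x_l-x|<r/2\},\qquad\sigma_l=x_l-x\neq0 .$$
For $j\le n$, the map $T^j$ is injective and is a translation on $(x-r,x+r)$. Hence, for $0\le j<j'<n$,
$$|x_{j'}-x_j|<r/2\iff j'-j\in L,\qquad\text{and then }x_{j'}-x_j=\sigma_{j'-j}.\tag{5}$$

All $\sigma_l$ with $l\in L$ have the same sign. Indeed, suppose $\sigma_l>0>\sigma_{l'}$, and let $U=(x-r/2,x+r/2)$. Then $T^l$ maps the points $y\le x$ of $U$ into $U$, and $T^{l'}$ maps the points $y>x$ of $U$ into $U$. So the whole forward orbit of $x$ stays in $\bigcup_{j<n}T^jU$. This set is at distance at least $r/2$ from $D$, which contradicts the density of the orbit.

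By (5), $L$ is therefore closed under positive differences. If $L\ne\emptyset$, all its elements are multiples of $q=\min L$, and we put $\rho=|\sigma_q|/r<\frac12$. If $L=\emptyset$, put $q=n$ and $\rho=1$. Let $m=\lfloor n/q\rfloor\ge1$.

By (5), the points $x_j$, $j<n$, with $j$ in a given class modulo $q$ form an arithmetic progression with step $\rho r$ and with $m$ or $m+1$ terms. Different progressions are at distance at least $r/2$ from each other. So the standing hypotheses of this section hold with $M=\min(m,1/\rho)$.

*Step 2: $\nu_\infty\ne0$.* By the choice of $r$, some $s_{a,j}$ equals $\pm1$. Along a subsequence the sign is constant. We treat the sign $+$; the other case is the mirror image, with $c^+$ in place of $c^-$.

For $a\in D$, the points of $Z_a=\{s_{a,j}:j<n\}\cap[1,\frac54]$ come from a single progression. That progression avoids $(a-r,a+r)$, so it lies entirely to the left of $a$. Hence $Z_a$ is either empty or of the form
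$$\{s_a+i\rho:\ 0\le i<m_a\}\cap[1,\tfrac54],\qquad s_a\ge1,\quad m_a\in\{m,m+1\}.$$

Along a subsequence there are a nonempty set $S\subset D$ and $\eta\in(0,\frac14)$ such that $s_a\to1$ for $a\in S$, and $Z_a\cap[1,1+\eta]=\emptyset$ for $a\notin S$. We may also assume that each $m_a-m$ is constant, and that $\rho$, $m$ and $m\rho$ converge in $[0,\infty]$. On $(-1,1+\eta)$,
$$\nu=\frac1M\sum_{a\in S}c^-(a)\sum_{0\le i<m_a}\delta_{s_a+i\rho}.$$
Put $c_S=\sum_{a\in S}c^-(a)$, which is nonzero by nonresonance. There are three cases.

* If $\lim\rho>0$, then $M$ has a finite limit and $\nu_\infty(\{1\})=c_S/\lim M\neq0$.
* If $m\rho\to0$, then $M=m$ and $\nu_\infty(\{1\})=\lim\sum_{a\in S}(m_a/m)c^-(a)$. This equals $c_S$ if $m\to\infty$. If $m$ is eventually constant, it is nonzero by nonresonance.
* If $\rho\to0$ and $m\rho\to\ell\in(0,\infty]$, then $\nu_\infty$ has the constant nonzero density $c_S/\min(\ell,1)$ on $(1,1+\min(\eta,\ell))$.

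In each case $\nu_\infty\ne0$. Lemma 5 and Proposition 4 finish the proof. ∎

## 5. Proof of Theorem 3

Let $\mathcal P_n$ be the partition of $I$ into half-open intervals by the points $T^{-j}a$, where $a\in D$ and $0\le j<n$. For $K\ge1$, call $n$ *$K$-regular* if the following hold for every $x\in I$.

* **(R1)** The atoms of $\mathcal P_n$ have length at least $1/(Kn)$, and the points $x_0,\dots,x_{n-1}$ are $1/(Kn)$-separated.
* **(R2)** These points meet every open subinterval of $I$ of length $K/n$.
* **(R3)** For each $a\in D$ and each sign there is $j<n$ with $0<\pm(x_j-a)\le K/n$ such that
$$|(a-x_j)-(b-x_{j'})|\ge1/(Kn)$$
for all $b\in D$ and $0\le j'<n$ with $(b,j')\neq(a,j)$.

An integer $\ell\ge0$ is *$K$-bad* if some $n\in[2^\ell,2^{\ell+1})$ is not $K$-regular. Call $T$ *tame* if it is ergodic and the upper density of the $K$-bad integers tends to $0$ as $K\to\infty$.

We show that almost every IET is tame, and that the conclusion of Theorem 3 holds for every tame IET.

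### 5.1. Almost every IET is tame

Fix an irreducible permutation $\pi$. We use the following standard facts, valid for almost every length vector $\lambda$; see [Vi] for an exposition.

The IET is ergodic [Ma, Ve] and its lengths are rationally independent. By Keane [K], rational independence implies that there are no periodic points, and that $T^la\ne b$ for $a,b\in D$ and $l\ge1$. By reflection the same holds for the left-continuous version of $T$.

Step $m$ of the Rauzy–Veech–Zorich induction partitions $I$ into $d$ towers, of widths $\lambda^m_i$ and heights $h^m_i$. Each floor is a half-open interval contained in one of the original intervals. The bottom floors form $[0,|\lambda^m|)$, where $|\lambda^m|=\sum_i\lambda_i^m$, and the first return map to this interval exchanges them.

Let $A_m$ be the matrix whose $(i,j)$ entry counts the passages of tower $i$ of step $m+1$ through tower $j$ of step $m$. We use the maximal row sum as the norm. By Zorich [Z], $A_m=A(\mathcal Z^m(\pi,\lambda))$, where the renormalization map $\mathcal Z$ preserves an ergodic probability measure $\mu$ equivalent to Lebesgue measure, and $\log\|A\|\in L^1(\mu)$. The products $A_{m-1}\cdots A_0$ are eventually positive, and $H_m=\max_ih_i^m$ is nondecreasing and grows exponentially.

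**Lemma 6.** *For almost every $\lambda$, the IET $T$ is tame.*

*Proof.* Given $L,Q\in\mathbb N$ and a rational $\eta>0$, call $m\ge L$ *good* if:

(a) $A_{m-1}\cdots A_{m-L}$ is positive and has norm at most $Q$, $\|A_m\|\le Q$, and $\min_i\lambda_i^m\ge|\lambda^m|/Q$;

(b) $|\langle v,\lambda^m\rangle|\ge\eta|\lambda^m|$ for all nonzero $v\in\mathbb Z^d$ with $\|v\|_\infty\le R$.

The constant $R=R(Q)$ is determined below. Goodness means that $\mathcal Z^{m-L}(\pi,\lambda)$ belongs to a certain set $\mathcal G$. By choosing $L$, then $Q$, then $\eta$, we can make $\mu(\mathcal G)$ arbitrarily close to $1$.

*Claim. There is $K=K(Q,\eta)$ such that, for all large good $m$, every $n\in[2H_m,2H_{m+1})$ is $K$-regular.*

The claim implies the lemma. The range $[2H_m,2H_{m+1})$ meets at most $2+\log_2\|A_m\|$ dyadic blocks. Only indices $m\le CN$ contribute to blocks with $\ell\le N$, where $C$ depends only on $T$. By the ergodic theorem, the $K$-bad integers have upper density at most
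$$C\int_{\mathcal G^c}\big(2+\log_2\|A\circ\mathcal Z^L\|\big)\,d\mu .$$
The integrand is integrable and its distribution does not depend on $L$. So this bound tends to $0$ with $\mu(\mathcal G^c)$.

We now prove the claim. By (a),
$$h_i^m\ge H_{m-L}\ge H_m/Q\ge H_{m+1}/Q^2>n/(2Q^2).$$
Since $\sum_i\lambda_i^mh_i^m=1$, we get $2/n\le|\lambda^m|\le2Q^2/n$. Thus the floors of step $m$ have width at least $2/(Qn)$, and those of step $m-L$ have width at most $Q|\lambda^m|\le2Q^3/n$.

An orbit segment of length $n\ge2H_m$ runs through a complete tower of step $m$. By positivity it visits every floor of step $m-L$. This gives (R2) with the constant $K_0=6Q^3$.

Write $u\equiv u'$ if $u-u'=\langle v,\lambda^m\rangle$ for some $v\in\mathbb Z^d$ bounded in terms of $Q$ alone. Let $\xi(y)$ be the distance from $y$ to the left end of its floor of step $m$, and put $\xi(1)=0$. We have three facts.

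* $\xi=0$ on $D\cup\{0,1\}$.
* If $|y-z|\le(K_0+1)/n$, then $y-z\equiv\xi(y)-\xi(z)$, because boundedly many floors lie between $y$ and $z$.
* $\xi(T^jy)\equiv\xi(y)$ for $0\le j\le n$. Indeed, $\xi$ changes only when the orbit leaves a top floor, which happens at most $2Q^2+1$ times. Each change is the difference of two subsums of $\sum_i\lambda_i^m$.

Consequently each of the following numbers is $\equiv0$:

1. the length of an atom of $\mathcal P_n$, if it is at most $1/n$;
2. $x_j-x_{j'}$ for distinct $j,j'<n$, if its modulus is at most $1/n$;
3. $(a-x_j)-(b-x_{j'})$ for $(a,j)\ne(b,j')$, if both brackets have modulus at most $(K_0+1)/n$.

Let $R(Q)$ bound the resulting integer vectors. By (b), each of these numbers is either zero or at least $2\eta/n$ in modulus.

Numbers of types 1 and 2 are nonzero. Suppose that a number of type 3 vanishes. Then $j\ne j'$, say $j'=j+l$ with $l\ge1$, and $x_{j+l}-x_j=b-a$. The left side is a sum of $l$ translation lengths
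$$w_i(\lambda)=\sum_{\pi(k)<\pi(i)}\lambda_k-\sum_{k<i}\lambda_k .$$
The right side is a linear form in $\lambda$ with coefficients in $\{0,\pm1\}$. By rational independence, the equality is an identity of linear forms.

Evaluate this identity at the vector $\tau_k=\pi(k)-k$. Irreducibility gives $w_i(\tau)\le-1$ for every $i$. Hence $l\le l_0:=\sum_k|\tau_k|$. For large $n$, the point $x_j$ lies in an atom of $\mathcal P_{l_0}$ with endpoint $a$, and $T^l$ is a translation on that atom. So the right-continuous or the left-continuous version of $T^l$ maps $a$ to $b$. This contradicts Keane's theorem.

Thus (R1) holds with $K=\max(K_0,1/\eta)$. So does (R3), taking any $j$ with $0<\pm(x_j-a)<K_0/n$. Such a $j$ exists by (R2). ∎

### 5.2. A power saving

From now on $T$ is tame and $\varphi=\varphi_0+g$ is as in Theorem 3. Power savings for Birkhoff sums over typical IETs go back to Zorich; see [FU] for singular cocycles. We derive the weak form that we need directly from tameness.

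**Lemma 7.** *There is $\theta\in(0,1)$ such that $\max_{k\le2^N}\|S_k\varphi\|_{L^1}\le2^{\theta N}$ for all large $N$.*

*Proof.* Fix $K$ such that the $K$-bad integers have upper density less than $1/20$, and fix $\kappa=2^u\ge K^2$ with $u\in\mathbb N$. For large $N$ there is a non-bad $\ell_0\in[N/4,N/2-1]$. There are also at least $N/4$ integers $\ell\in[N/2,N]$ such that neither $\ell$ nor $\ell+u$ is bad. Select at least $N/(4(u+5))$ of these, with mutual distances at least $u+5$.

Put $n_0=2^{\ell_0}$. Let $\psi$ have zero mean and be constant on the atoms of $\mathcal P_{n_0}$. Let $n=2^\ell$ for a selected $\ell$, and suppose that for some $\sigma\ge0$ and $0\le b\le n/8$,
$$S_k\psi\le\sigma(k+b)\quad\text{everywhere, for all }k\ge0.\tag{6}$$

The function $S_{n/2}\psi$ has zero mean and is constant on the atoms of $\mathcal P_n$. So it is nonpositive on some atom. By (R1) for $n$ and (R2) for $\kappa n$, every orbit segment of length $\kappa n$ meets that atom. Hence every segment of length $2\kappa n$ contains a block of length $n/2$ with nonpositive sum. Applying (6) to the two remaining pieces gives
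$$S_{2\kappa n}\psi\le\sigma(2\kappa n-n/2+2b)\le2\kappa n\sigma',\qquad\sigma'=\Big(1-\frac1{8\kappa}\Big)\sigma .$$
Split an arbitrary segment into blocks of length $2\kappa n$ and a remainder. The remainder contributes at most $\sigma(2\kappa n+b)\le3\kappa n\sigma'$. So (6) holds with $(\sigma',3\kappa n)$ in place of $(\sigma,b)$.

The next selected scale is at least $32\kappa n$, so we can iterate, starting from $(\|\psi\|_\infty,0)$. Applying the result to $\pm\psi$, we find $\eta\in(0,\frac14]$, depending only on $\kappa$, such that
$$\|S_k\psi\|_\infty\le(1+3\kappa)\,2^{(1-\eta)N}\|\psi\|_\infty\qquad(k\le2^N).\tag{7}$$

Fix $\gamma'\in(\gamma,1)$, where $\gamma$ is the exponent of $\varphi_0$. Put $\varepsilon=2^{-\eta N/2}$ and $\varphi_\varepsilon=\varphi\,1_{\{\operatorname{dist}(\cdot,D)>\varepsilon\}}$. Integrating the bound on $\varphi_0''$ shows that $\varphi_\varepsilon$ has supremum norm and variation $O(1/\varepsilon)$, and that $\|\varphi-\varphi_\varepsilon\|_1=O(\varepsilon^{1-\gamma'})$.

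By (R2), applied to a backward orbit segment of a point of $D$, the atoms of $\mathcal P_{n_0}$ have length at most $K2^{-N/4}$. Therefore $\psi=\mathbb E(\varphi_\varepsilon\mid\mathcal P_{n_0})-\int\varphi_\varepsilon$ satisfies
$$\|\psi\|_\infty=O(1/\varepsilon),\qquad\|\varphi-\psi\|_1=O(\varepsilon^{1-\gamma'}+2^{-N/4}/\varepsilon).$$
The lemma follows from (7) and $\|S_k\varphi\|_1\le\|S_k\psi\|_\infty+2^N\|\varphi-\psi\|_1$. ∎

### 5.3. Returns at regular times

**Lemma 8.** *For every $B$ of positive measure there are $K$ and a sequence of returns $(x,n)$ to $B$, with $n\to\infty$, such that $n$ is $K$-regular and $\operatorname{dist}(x_j,D)\ge1/(Kn)$ for $0\le j<n$.*

*Proof.* We use a combinatorial fact.

*If $V\subset\mathbb Z$ is finite and, for each $v\in V$, the numbers $\lfloor\log_2|v-v'|\rfloor$ with $v'\in V\setminus\{v\}$ take at most $b$ values, then $\#V\le4^b$.*

We may take $b$ to be an integer, and the case $b=0$ is clear. If $\operatorname{diam}V\in[2^\ell,2^{\ell+1})$, split $V$ into four pieces of diameter less than $2^{\ell-1}$. Every $v\in V$ is at distance at least $2^{\ell-1}$ from some point of $V$. So each piece satisfies the hypothesis with $b-1$, and the fact follows by induction.

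Choose $\delta>0$ with $4\delta/|B|<1-\theta$. Then choose $K$ such that the upper density of the $K$-bad integers, plus $8d/K$, is less than $\delta$. Suppose that for some $\ell_1$, no return with $n\ge2^{\ell_1}$ has the required properties.

Call $\ell$ *exceptional for $y$* if $\ell<\ell_1$, or $\ell$ is $K$-bad, or
$$\operatorname{dist}(T^jy,D)<1/(K2^\ell)\quad\text{for some }|j|<2^{\ell+1}.$$
For each $\ell$, the last condition holds on a set of measure at most $8d/K$. Let $b(y)$ be the number of $\ell\in[0,N)$ that are exceptional for $y$. For large $N$ we have $\int b\le\delta N$. Hence
$$B'=\{y\in B:\ b(y)\le2\delta N/|B|\}$$
has measure at least $|B|/2$.

Put $R=4\cdot2^{\theta N}/|B|$. By Lemma 7, for each $j<2^N$ the set of $x$ with $x_j\in B'$ and $|S_j\varphi(x)|\le R$ has measure at least $|B|/4$. So some $x$ satisfies these conditions for at least $2^N|B|/4$ values of $j$. By the pigeonhole principle, there is a set $V$ of these values, with
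$$\#V\ge c\,2^{(1-\theta)N},$$
on which $j\mapsto S_j\varphi(x)$ stays in one interval of length $1$. Here $c>0$ does not depend on $N$.

For $j<j'$ in $V$, the pair $(x_j,\,j'-j)$ is a return to $B$. The integer $\lfloor\log_2(j'-j)\rfloor$ must be exceptional both for $x_j$ and for $x_{j'}$. Otherwise this return would have the required properties and length at least $2^{\ell_1}$.

The combinatorial fact now gives $\#V\le2^{4\delta N/|B|}$. For large $N$ this contradicts the choice of $\delta$. ∎

### 5.4. End of the proof

Let $B$ have positive measure. We may assume that $B$ is bounded away from $0$ and $1$. Take the returns of Lemma 8, and put $r=1/(Kn)$ and $M=1$. By (R1), the standing hypotheses of Section 4 hold for $\varphi_0$.

Choose a side of a point $a\in D$ with nonzero coefficient. By (R3), there is a point $x_j$ on that side with $1\le|s_{a,j}|\le K^2$, such that all other $s_{b,j'}$ are at distance at least $1$ from $s_{a,j}$. Along a subsequence, $\nu_\infty$ therefore has an atom whose mass is that coefficient. So Lemma 5 applies to $f_0(t)=S_n\varphi_0(x+rt)$.

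Next we show that $g$ contributes only an affine function, up to a small error. The intervals $[x_j,x_j+r/2]$, $j<n$, are disjoint and miss $D$. Given $\varepsilon>0$, choose $g_1\in C^2[0,1]$ with $\int|g'-g_1'|<\varepsilon$, where $g'$ is the almost everywhere derivative. For $t\in[0,\frac12]$,
$$|S_ng(x+rt)-S_ng(x)-rt\,S_ng_1'(x)|\le\varepsilon+nr^2\|g_1''\|_\infty .$$
Since $nr^2\to0$ and $\varepsilon$ is arbitrary, there are affine functions $p$ such that $f=f_0+p$ satisfies
$$\sup_{t\in[0,1/2]}|S_n\varphi(x+rt)-f(t)|\to0 .$$

If $\varphi_0\in\mathcal C_\gamma^\infty$, Lemma 5 gives $k\ge2$ with $|f^{(k)}|=|f_0^{(k)}|\asymp\Lambda$ on some $[0,t_0]$. This is what Proposition 4 requires.

If $\varphi_0\in\mathcal C_0$, then $\Lambda=1$ and $f''\to G$ uniformly. There are two cases.

* If $|f'(0)|\to\infty$ along a subsequence, then $|f'|\asymp|f'(0)|$, and we take $k=1$.
* Otherwise, since $f(0)$ is bounded, a subsequence of the functions $f$ converges uniformly to an analytic function $f_\infty$ with $f_\infty''=G\not\equiv0$. Some derivative $f_\infty^{(k)}$, $k\ge2$, is nonzero on an interval $[0,t_0]$, and we use $f_\infty$ in place of $f$.

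In all cases the hypothesis of Proposition 4 holds. This proves Theorem 3. ∎

## 6. Locally Hamiltonian flows

We use the setting of [BFT, §2]. Let $\Phi_t$ be a smooth area-preserving flow on a compact surface, with isolated fixed points, such that every saddle connection is a loop. Assume that every saddle $\sigma$ is *perfect*. This means that in a local coordinate $z$ the flow is
$$\dot z=m\bar z^{m-1}/V(z),$$
where $V>0$ is smooth and $m=m_\sigma\ge2$. Nondegenerate saddles are perfect, with $m=2$.

Let $M'$ be a minimal component, and let $J\subset M'$ be a compact transversal arc avoiding the saddle loops. The return map to $J$ is an IET $T$, where $D$ consists of the interior points whose orbits meet a saddle or an end of $J$ before returning to the interior of $J$. As in [BFT], "almost every flow" refers to a full-measure set of IETs. By Lemma 6, $T$ is tame for almost every flow.

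For a function $f$ on the surface, consider the extension
$$\Phi^f_t(x,y)=\Big(\Phi_tx,\ y+\int_0^tf(\Phi_sx)\,ds\Big)\quad\text{on }M'\times\mathbb R .$$
It is ergodic if and only if $T_{\varphi_f}$ is, where $\varphi_f$ is the integral of $f$ up to the first return to $J$.

At a saddle, let $\zeta=e^{i\pi/m}$, and let $P_k$ be the homogeneous term of degree $k$ in the Taylor expansion of $fV$. Orbits of $M'$ that arrive close to one side of an incoming separatrix pass through a *chain* $\ell$ of sectors $\{l\pi/m\le\arg z\le(l+1)\pi/m\}$, joined by saddle loops. Put
$$C_{\sigma,\ell}(f)=\sum_{l\in\ell}\big(P_{m-2}(\zeta^l)+P_{m-2}(\zeta^{l+1})\big).$$
Up to the factor $(m-2)!$, this is the distribution $\mathfrak C^{m-2}_{\sigma,\ell}(f)$ of [BFT]. For a nondegenerate saddle it is a positive multiple of $f(\sigma)$.

**Corollary 9.** *Suppose that $T$ is tame. Let $f$ be of class $C^{\max m_\sigma}$, the maximum being over the saddles of $M'$, and let $f$ have zero mean on $M'$. If $\varphi_f$ is unbounded, then $\Phi^f$ is ergodic. This is the case whenever some $C_{\sigma,\ell}(f)$ is nonzero.*

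Conjecture 2.3 of [BFT] predicts ergodicity for typical flows when some $C_{\sigma,\ell}(f)\ne0$ and, in addition, all Forni distributions and all lower-order saddle distributions vanish on $f$. These additional conditions imply zero mean, by the deviation formula [BFT, Theorem 2.1]. The conjecture is proved there for flows without saddle loops, and for hyperelliptic components of flows with one saddle. Corollary 9 proves it for almost every flow, assuming only zero mean in place of the additional conditions.

*Proof.* In a sector, use the coordinate $w=z^m=v\pm is$ with $s>0$. The flow preserves $s$, and $\dot v=m^2|w|^{2-2/m}/V$. For a small fixed $\rho$, the integral of $f$ over the passage $|v|\le\rho$ is
$$m^{-2}\int_{-\rho}^{\rho}(fV)(z)\,|w|^{-2+2/m}\,dv .$$
Write $fV=\sum_{k\le m-2}P_k+R$, with $R=O(|z|^{m-1})$ and $\nabla R=O(|z|^{m-2})$.

The $s$-derivative of the integrand coming from $R$ is $O(|w|^{-2+1/m})$. So the contribution of $R$ has derivative $O(s^{-1+1/m})$, and it is absolutely continuous.

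The integrand $Q=m^{-2}P_k(z)|w|^{-2+2/m}$ is homogeneous in $(v,s)$ of degree $-1-\gamma$, where $\gamma=(m-2-k)/m\in[0,1)$. Euler's identity gives $s\,\partial_sQ+\gamma Q=-\partial_v(vQ)$. Thus $Y(s)=\int_{-\rho}^\rho Q\,dv$ satisfies
$$sY'+\gamma Y=b(s):=-\rho\big(Q(\rho,s)+Q(-\rho,s)\big),$$
and $b$ is smooth up to $s=0$.

If $\gamma>0$, then $Y$ is a multiple of $s^{-\gamma}$ plus the smooth function $\int_0^1t^{\gamma-1}b(st)\,dt$. If $\gamma=0$, then $Y$ is $b(0)\log s$ plus a smooth function, where in sector $l$
$$b(0)=-m^{-2}\big(P_{m-2}(\zeta^l)+P_{m-2}(\zeta^{l+1})\big).$$
The parts of the orbit away from the saddles contribute $C^1$ functions of $s$.

Near each end of an exchanged interval, $s$ is proportional to the distance to that end. So there $\varphi_f$ is a finite linear combination of $\log s$ and powers $s^{-\gamma}$ with $0<\gamma<1$, plus an absolutely continuous function. At the end corresponding to the chain $\ell$, the coefficient of $\log s$ is $-m^{-2}C_{\sigma,\ell}(f)$. If it is nonzero, $\varphi_f$ is unbounded.

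Move any singularities at the ends of $J$ to $D$, as in the Remark in Section 1. No cancellation occurs, because an end of $J$ does not lie on both an incoming and an outgoing separatrix. If $\varphi_f$ is unbounded, the resulting cocycle has the form required in Theorem 3, with $\gamma$ the largest exponent that occurs with a nonzero coefficient (the logarithm counting as $\gamma=0$). Section 5 proves ergodicity of such cocycles for every tame $T$. ∎

## 7. A non-ergodic example

The following is a logarithmic version of the step-function coboundaries studied by Conze and Marco [CM].

**Proposition 10.** *There are an irrational rotation and a zero-mean function $\varphi$, smooth except for four logarithmic singularities lying on four distinct orbits, such that $T_\varphi$ is not ergodic.*

*Proof.* Let $\|\cdot\|$ denote the distance to $\mathbb Z$. Choose an irrational $\alpha$ with $\liminf_q q^2\|q\alpha\|=0$, and put
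$$N(\beta)=\Big(\sum_{k\ge1}\frac{\|k\beta\|^4}{k^2\|k\alpha\|^2}\Big)^{1/4}.$$
The function $N$ is subadditive and lower semicontinuous. Since $\|kq\alpha\|\le q\|k\alpha\|$,
$$N(q\alpha)^4\le q^2\sum_{k\ge1}\|kq\alpha\|^2/k^2\le Cq^2\|q\alpha\| .$$

Choose $q_j$ with $\sum_jN(q_j\alpha)<\infty$ and $\|q_{j+1}\alpha\|<\|q_j\alpha\|/3$. The subseries of $\sum_jq_j\alpha$ give uncountably many $\beta\in\mathbb T$ with $N(\beta)<\infty$. Pick two of them such that none of $\beta$, $\beta'$, $\beta\pm\beta'$ lies in $\mathbb Z\alpha$ modulo $1$.

Let $u(x)=\log|2\sin\pi x|$, so that $\hat u(k)=-1/(2|k|)$ for $k\ne0$. Put
$$\varphi(x)=u(x)-u(x+\beta)-u(x+\beta')+u(x+\beta+\beta').$$
By Cauchy–Schwarz,
$$\sum_{k\ne0}\frac{|\hat\varphi(k)|^2}{|e^{2\pi ik\alpha}-1|^2}\le C\,N(\beta)^2N(\beta')^2<\infty .$$
So $\varphi=\psi\circ T-\psi$ with $\psi\in L^2$, and $y-\psi(x)$ is a nonconstant invariant function. ∎

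Cut the circle at $\alpha$ and let $D$ be the set of the four singular points. We obtain an ergodic IET satisfying Keane's condition, and a non-ergodic cocycle in $\mathcal C_0^\infty$ whose coefficients all equal $\pm1$. Thus nonresonance in Theorem 2(b) cannot be replaced by nonvanishing of the coefficients. Likewise, "almost every" in Theorem 3 cannot be replaced by "ergodic and satisfying Keane's condition".
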